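\documentclass[11pt]{article}

\usepackage{a4wide}
\usepackage{cite}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\pr}{pr}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Ql}{\mathbb{Q}_\ell}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bE}{\mathbf{E}}
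\newcommand{\MF}{\boldsymbol{\mathcal{M}}_F}
\newcommand{\Jaff}{J_{\mathrm{aff}}(X)}
\newcommand{\pD}{{}^{p}\!D}
\newcommand{\pH}{{}^{p}\!H}
\newcommand{\eps}{\varepsilon}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\baselineskip 21pt
\noindent
{\LARGE The cohomology of affine Jacobi varieties \\[3mm]
and the equidistribution of polynomial matrices}
\\[5mm]
\baselineskip 15pt
\parskip 2pt
\begin{small}
\textbf{Abstract:} ~
We study the affine Jacobi variety $J(X)-\Theta$ of an $N$-sheeted cover $X$
of the projective line. For a spectral curve it is the set of gauge
equivalence classes of $N$ by $N$ polynomial matrices with a given
characteristic polynomial. For every $N$ and every smooth spectral curve we
determine its cohomology in a range of degrees which grows linearly with the
genus. Besides the classes coming from $J(X)$, there is one generator in each
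of the degrees $3,5,\dots,2N-3$. By the same method we prove Duke's
equidistribution theorem for $\PGL_N$ over $\FF_q(z)$, in every rank, at every
level and with a power saving, when $q$ is large and prime to $2N$. It applies
to the maximal orders of extensions which have no subfield of small genus. In
particular we count the polynomial matrices over $\FF_q$ with a given
characteristic polynomial.
\end{small}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Many completely integrable systems are described by a matrix which depends
polynomially on a spectral parameter, and their invariant manifolds are affine
parts of Jacobi varieties. The basic model is the following. Fix $N\geq 2$,
$m\geq1$ and
\begin{equation}\label{F}
  F(z,w)=w^N-f_1(z)w^{N-1}+\cdots+(-1)^Nf_N(z),\qquad \deg f_i\leq im,
\end{equation}
and suppose that the curve $X$ defined by $F=0$ in the total space of
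$\cO_{\PP^1}(m)$ is smooth. Its genus is $g=\frac12(N-1)(Nm-2)$. Let $\MF$ be
the set of conjugacy classes of $N$ by $N$ matrices of degree at most $m$ with
characteristic polynomial $F$. Extending Mumford's construction for $N=2$
\cite{Mumford}, Beauville identified $\MF$ with the affine Jacobi variety
$\Jaff=\Pic^{g-1}(X)-\Theta$ \cite{Beauville}. Explicit representatives of the
classes were found by Smirnov and Zeitlin \cite{SZ} and by Inoue \cite{Inoue},
who applied them to the extended Lotka-Volterra lattice. Behind this
identification is the cartesian square
\begin{equation}\label{square}
  \begin{array}{ccl}
    \Jaff & \subset & \Pic^{g-1}(X)\\[1mm]
    \big\downarrow & & \quad\big\downarrow\,{\scriptstyle a:\ L\,\mapsto\,\pi_*L}\\[1mm]
    \{\cO(-1)^N\} & \subset & \ \Bun
  \end{array}
\end{equation}
where $\pi:X\to\PP^1$ is the projection and $\Bun$ is the stack of vector
bundles of rank $N$ on $\PP^1$. The square makes sense for any cover $\pi$ of
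degree $N$. How the Jacobi variety is spread over $\Bun$ has been asked in two
forms.

The first is topological. Nakayashiki and Smirnov showed that the observables
of the integrable system, regarded as a module over the commuting flows, are
governed by the cohomology of $\Jaff$ \cite{NS1}. For $N=2$ this cohomology was
computed by Nakayashiki \cite{Nakayashiki}, and hyperelliptic variants were
treated in \cite{IY}. For $N\geq3$ the authors of \cite{NS2} gave a conditional
formula for the Euler characteristic, and noted that they had no conjecture for
the cohomology itself. A class which does not come from $J(X)$ appears already
in the genus three example of \cite{MS}. Lefschetz theorems are known for
Brill-Noether loci \cite{Debarre}, and the map $a$ is smooth for a general
cover \cite{Larson}, but spectral curves are far from general.

The second is arithmetic. Over a finite field, the distribution of the bundles
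$\pi_*L$ is the analogue of the distribution of the ideal classes of a number
field in the space of lattices. For number fields, equidistribution is Duke's
theorem when $N=2$ \cite{Duke}. It was proved without a rate for $N=3$ by
Einsiedler, Lindenstrauss, Michel and Venkatesh \cite{ELMV}, and totally real
fields of prime degree are treated in the recent preprint \cite{OpenAI}. Shende
and Tsimerman studied the case $N=2$ over $\FF_q(z)$ and related it to the
cohomology of theta divisors \cite{ST}. We know of no result with a power
saving for $N\geq3$, over number fields or over function fields, which applies
to each individual field of a large class.

In this paper we treat both questions for every $N$. Let $\pi:X\to\PP^1$ be a
cover of degree $N$ by a smooth, projective, geometrically connected curve of
genus $g$. Working over an algebraic closure, we put
\begin{equation}\label{gamma}
  \gamma=\min\{\,g(X')~|~\pi\text{ factors as }X\to X'\to\PP^1,\
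  \deg(X'\to\PP^1)>1\,\}.
\end{equation}
Thus $\gamma=g$ if $N$ is prime or, more generally, if the monodromy of $\pi$
is primitive. For every smooth spectral curve we have $\gamma\geq m-1$ (see
\S\ref{sec:spectral}). Throughout, $\eps$ and $C$ are positive constants which
depend only on $N$, and cohomology has coefficients in $\Ql$. Let
$\theta\in H^2(J(X))$ be the class of $\Theta$.

\begin{theorem}\label{th:cohomology}
  Let $\pi$ be defined over $\mathbb{C}$, or over $\overline{\FF}_p$ with
  $p\nmid 2N$. There are classes $\xi_i\in H^{2i-1}(\Jaff)$,
  $2\leq i\leq N-1$, such that the natural map
  $$
    H^*(J(X))/(\theta)\ \otimes\ \textstyle\bigwedge(\xi_2,\dots,\xi_{N-1})
    \longrightarrow H^*(\Jaff)
  $$
  is bijective in all degrees $k\leq\eps\gamma-C$.
\end{theorem}

Next let $\pi$ be defined over $\FF_q$, and let $D$ be an effective divisor of
degree $n\geq1$ on $\PP^1_{\FF_q}$. A level structure on a bundle $E$ is an
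isomorphism $\alpha:\cO_D^N\to E|_D$, taken up to units of $\cO_D$. Fix an
integer $d$ and an $\cO_D$-basis of $\cO_{\pi^*D}$. Then a line bundle $L$ of
degree $d$, with a trivialization $\tau$ along $\pi^*D$, gives a level structure
on $\pi_*L$. Let $\cX$ be the set of isomorphism classes of pairs
$\bE=(E,\alpha)$ over $\FF_q$ of rank $N$ and degree $d-g+1-N$. It carries two
probability measures. The first, $\mu$, is proportional to $1/|\Aut\bE|$. The
second, $\mu_X$, is the image of the uniform measure on the finite set of pairs
$(L,\tau)$.

The union of the sets $\cX$ for $d$ modulo $N$ is the quotient of
$\PGL_N(\FF_q(z))\backslash\PGL_N(\mathbb{A})$ by the principal congruence
subgroup of level $D$. In these terms $\mu$ is the Haar measure, and $\mu_X$ is
the measure of a packet of torus orbits attached to the maximal order of
$\FF_q(X)$.

\begin{theorem}\label{th:duke}
  If $q$ is prime to $2N$, then
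  $$
    \sum_{\bE\in\cX}\bigl|\mu_X(\bE)-\mu(\bE)\bigr|
    \ \leq\ C^{\,g}\,q^{-\eps\gamma+C(n+1)}.
  $$
\end{theorem}

For $\gamma\geq\lambda g$ and $q\geq q_0(N,\lambda)$, the packets therefore
equidistribute exponentially fast in $g$, that is, with a power saving in the
discriminant. The level may grow like a small multiple of $g$. Some condition
on $\gamma$ is needed, because for $\gamma=0$ certain bundles may never occur as
$\pi_*L$. For the matrices we obtain the following.

\begin{corollary}\label{cor:matrices}
  Let $q\geq q_0(N)$ be prime to $2N$, and let $F\in\FF_q[z,w]$ be as in
  \eqref{F} with $X$ smooth. The number of $N$ by $N$ matrices over $\FF_q[z]$
  of degree at most $m$ with characteristic polynomial $F$ is
  $$
    |\PGL_N(\FF_q)|\cdot|J(X)(\FF_q)|\cdot\prod_{i=1}^{N-1}(1-q^{-i})
    \cdot(1+R),\qquad |R|\leq q^{C-\eps m}.
  $$
  If $b(z)\in\FF_q[z]$ has degree between $1$ and $\eps m$, the distribution of
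  these matrices modulo $b$ is within $q^{C-\eps m}$, in total variation, of
  the uniform distribution on the conjugacy class of the companion matrix.
\end{corollary}

The paper has the following plan. In \S2 we show that the critical locus of $a$
has codimension at least $\eps\gamma-C$, and we construct a compact family of
deformations of $a$. In \S3 we deduce that the direct image of the constant
sheaf by $a$ is constant in low degrees, and prove
Theorem \ref{th:cohomology}. In \S4 we prove Theorem \ref{th:duke} and
Corollary \ref{cor:matrices}. The proofs of three lemmas are given in the
appendices.

The fibres of $a$ are not compact, and this is the main obstacle to comparing
them. We get around it by a fact special to $\overline{\FF}_p$: a generalized
Jacobian contains an abelian variety isogenous to $J(X)$. On this abelian
variety a Hecke modification can be made along any fixed direction, so that the
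map $a$ moves in a proper family over a projective space. The use of vanishing
cycles together with Katz's bound on Betti numbers follows Sawin \cite{Sawin},
and the strategy of passing from stable cohomology to equidistribution is that
of \cite{ST}. Our constants are poor. We do not determine the cohomology near
the middle degree, and we do not treat small $q$ or non-maximal orders.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The direct image map and its critical locus}

\subsection{Preliminary}

In \S2 and \S3 we work over $\FF=\overline{\FF}_p$ with $p\nmid2N\ell$, so that
$\pi$ is separable. The complex case is deduced at the end of
\S\ref{sec:koszul}. The values of $\eps$ and $C$ may change from line to line,
and Tate twists are omitted. We write $\cO$ and $\omega$ for the structure sheaf
and the canonical sheaf of $\PP^1$. We put $\cA=\pi_*\cO_X$, which is a bundle of
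degree $-(g+N-1)$.

For $E=\bigoplus_i\cO(e_i)$ with $e_1\geq\cdots\geq e_N$ we call
$\sigma(E)=e_1-e_N$ the width of $E$. The isomorphism class of $E$ is a smooth
locally closed substack $j_e:\Sigma_e\to\Bun$, of codimension
$u(e)=h^1(\End E)\geq\sigma(E)-1$. The group $\Aut E$ is connected, and its
dimension is $N^2+u(e)\leq N^2(\sigma(E)+1)$.

For an effective divisor $D$ of degree $n\geq1$, let $\Bun_D$ be the stack of
bundles with a level structure. Let $\Pic^d_D$ be the variety of pairs
$(L,\tau)$ as in \S1. It is a torsor under the generalized Jacobian
$J_D=\Pic^0_D$, which is an extension of $J(X)$ by the connected affine group
$$
  T=H^0(\cO_{\pi^*D})^\times/\FF^\times,\qquad \dim T=Nn-1.
$$
The direct image defines a morphism $\Pic^d_D\to\Bun_D$, again denoted by $a$.

On a smooth variety or stack we shift the perverse $t$-structure so that the
constant sheaf $\Ql$ is perverse. With this convention
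$\pD^{\geq0}\subset D^{\geq0}$ and $D^{\leq0}\subset\pD^{\leq0}$. We use the
following standard facts \cite[\S4]{BBD}, \cite[\S4]{Illusie}.
\begin{itemize}
\item[(P1)] Pull-back by a morphism of smooth stacks preserves $\pD^{\geq0}$.
  For a smooth morphism it is $t$-exact, and the direct image then preserves
  $\pD^{\geq0}$.
\item[(P2)] Let $B$ be closed of codimension at least $c$ in a smooth variety
  $Y$. If $\cG\in\pD^{\geq0}$, then $H^k_B(Y,\cG)=0$ for $k<c$. If
  $\cG\in\pD^{\leq b}$ is supported on $B$, then $H^k_c(Y,\cG)=0$ for
  $k>2\dim Y-c+b$.
\item[(P3)] The nearby cycle functor is $t$-exact.
\end{itemize}

\subsection{Codimension of the critical locus}

Let $L$ be a line bundle on $X$ and $E=\pi_*L$. Then $\cA$ is a subbundle of
$\End E$, and we put
$$
  \cV(L)=\End E/\cA .
$$
For a rational section $\psi$ of $\End E\otimes\omega$, the linear form
$x\mapsto\Tr(\psi x)$ on $\FF(X)$ corresponds by trace duality to a rational
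differential on $X$. We denote it by $\Delta\psi$. The resulting map
$$
  \Delta:H^0(\End E\otimes\omega(D))\to H^0(\omega_X(\pi^*D))
$$
is the Serre dual of $H^1(\cA(-D))\to H^1(\End E(-D))$.

\begin{lemma}\label{lem:slope}
  Let $L$ be a general line bundle of degree congruent to $g-1$ modulo $N$. Then
  $\End E$ is trivial, and every line bundle summand of $\cV(L)$ has degree at
  least $\eps\gamma-C$.
\end{lemma}
The proof is given in Appendix A.

\begin{proposition}\label{prop:codim}
  Let $\Omega\subset H^0(\omega_X(\pi^*D))$ be a subspace of dimension $\rho$.
  Let $B\subset\Pic^d(X)$ be the set of $L$ for which there is a nonzero
  traceless $\psi\in H^0(\End E\otimes\omega(D))$ with $\Delta\psi\in\Omega$.
  Then $B$ is closed, and its codimension is at least $\eps\gamma-C(n+\rho+1)$.
\end{proposition}
{\em Proof.}
Call $\psi$ admissible if it is traceless and $\Delta\psi\in\Omega$. The
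admissible $\psi$ form the kernel of a map of vector bundles on $\Pic^d(X)$, so
$B$ is closed. Let $B'$ be an irreducible component, of codimension $c$.

If $Z$ is a proper irreducible closed subset of a component of $\Pic(X)$, then
$\{L(-P)\,|\,L\in Z,\ P\in X\}$ has larger dimension than $Z$. Otherwise $Z$
would be invariant under $J(X)$. Choose $c'$ with $c\leq c'<c+N$ and
$d-c'\equiv g-1$ modulo $N$. Then $(L,D')\mapsto L(-D')$ maps $B'\times X^{c'}$
onto $\Pic^{d-c'}(X)$. Take a general pair $(L,D')$. Then $L$ is a smooth point
of $B'$, the admissible sections form a vector bundle on $B'$ near $L$, and
Lemma \ref{lem:slope} holds for $L_0=L(-D')$. Fix an admissible $\psi\neq0$ for
$L$.

Suppose first that $\psi$ commutes with $\FF(X)$. Then it is a section of
$\cA(n-2)$, and it is not a scalar because $p\nmid N$. It generates an
intermediate field of some degree $N'>1$. The curve of this field is birational
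to a curve of degree $N'$ in the total space of $\cO(n-2)$, so its genus is at
most $N^2n$. Hence $\gamma\leq N^2n$, and there is nothing to prove.

Otherwise put $E_0=\pi_*L_0$, $\cV=\cV(L_0)$ and $D_1=D+\pi_*D'$. We regard
$\psi$ as a section of $\End E_0\otimes\omega(D_1)$, which does not change
$\Delta\psi$. Since $\Tr(\psi[\eta,x])=\Tr(\eta[x,\psi])$, the sheaf map
$$
  \Lambda:\cV\to\cA^\vee\otimes\omega(D_1),\qquad
  \eta\mapsto\bigl(x\mapsto\Tr(\psi[\eta,x])\bigr)
$$
is nonzero. It is therefore injective on some line bundle summand of $\cV$. By
Lemma \ref{lem:slope}, the rank of $\Lambda$ on $H^0(\cV)$ is at least
$\eps\gamma-C$.

We now bound this rank from above. As $H^1(\End E_0)=0$, the connecting map
$\partial:H^0(\cV)\to H^1(\cA)$ is onto. Let $\eta\in H^0(\cV)$ be such that
$\partial\eta$ is tangent to $B'$ at $L$, and deform $L$ in this direction over
$\FF[t]/(t^2)$, keeping $D'$ fixed. Local lifts of $\eta$ trivialize the induced
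deformation of $E_0$. In this trivialization $x\in\cA$ acts, up to the sign of
$\eta$, as $x+t[\eta,x]$. The section $\psi$ extends to an admissible section
$\psi+t\psi_1$ with $\psi_1\in H^0(\End E_0\otimes\omega(D_1))$. The coefficient
of $t$ in the admissibility condition gives
$$
  \Lambda\eta+\Delta\psi_1\in\Omega .
$$
So $\Lambda$ sends a subspace of codimension at most $c$ into a space of
dimension at most $\rho+N^2(n+c')$. Therefore
$\eps\gamma-C\leq c+\rho+N^2(n+c+N)$, and the assertion follows. $\square$

\subsection{A compact family}

\begin{proposition}\label{prop:Y}
  There is an abelian subvariety $Y\subset J_D$ such that $Y\to J(X)$ and
  $Y\times T\to J_D$ are isogenies. For every $d$ there is a closed subset
  $B\subset\Pic^d(X)$ of codimension at least $\eps\gamma-C(n+1)$ with the
  following property. The restriction of $a:\Pic^d_D\to\Bun_D$ to any $Y$-orbit
  is smooth at all points which do not lie over $B$.
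\end{proposition}
{\em Proof.}
We have $\mathrm{Ext}(J(X),\mathbb{G}_m)=J(X)^\vee(\FF)$ and
$\mathrm{Ext}(J(X),\mathbb{G}_a)=H^1(J(X),\cO_{J(X)})$ \cite[Ch.~VII]{Serre}.
Both are torsion groups, because $\FF=\overline{\FF}_p$. Hence the class of
$J_D$ in $\mathrm{Ext}(J(X),T)$ is torsion, and the multiplication by some
positive integer lifts to a homomorphism $J(X)\to J_D$. Let $Y$ be its image.

The Lie algebra of $J_D$ is $H^1(\cA(-D))$. Let
$\Omega\subset H^0(\omega_X(\pi^*D))$ be the annihilator of the Lie algebra of
$Y$; its dimension is $Nn-1$. The deformations of $(E,\alpha)$ are given by
$H^1$ of the sheaf of endomorphisms which are scalar along $D$. The dual space
consists of those $\psi\in H^0(\End E\otimes\omega(D))$ whose trace has no pole,
and such a trace is zero. The transpose of the differential of $a$ is $\Delta$.
So $a$ is smooth along a $Y$-orbit exactly where no such $\psi\neq0$ has
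$\Delta\psi\in\Omega$, and Proposition \ref{prop:codim} applies. $\square$

\begin{lemma}\label{lem:lisse}
  Let $Y$ be a smooth projective variety of dimension $g$, and $B\subset Y$ a
  closed subset of codimension at least $c$. Let $W$ be a smooth variety and
  $\Phi:Y\times W\to\mathfrak{M}$ a morphism to a smooth stack, such that
  $\Phi(\,\cdot\,,s)$ is smooth on $Y-B$ for every $s\in W$. Let $\cG$ be a
  constructible complex on $\mathfrak{M}$, and $\pr:Y\times W\to W$ the
  projection.
  \\
  (i) If $\cG\in\pD^{\geq0}$, then $R^k\pr_*\Phi^*\cG$ is lisse for $k\leq c-2$.
  \\
  (ii) If $\cG\in D^{\leq b}$, then $R^k\pr_*\Phi^*\cG$ is lisse for
  $k\geq2g-c+b+2$.
\end{lemma}
{\em Proof.}
The map $(\Phi,\pr):(Y-B)\times W\to\mathfrak{M}\times W$ is smooth. A
constructible complex is universally locally acyclic over the ground field
\cite[Th.\ finitude, 2.16]{SGA}. Hence $\Phi^*\cG$ is universally locally acyclic
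over $W$ outside $B\times W$.

It suffices to show that the specialization maps along traits in $W$ are
bijective in the stated degrees. As $Y$ is proper, the cone of such a map is
$R\Gamma(Y,\mathcal{F})$. Here $\mathcal{F}$ is the cone of the map from the
restriction of $\Phi^*\cG$ to the special fibre to the nearby cycles, and it is
supported on $B$. By (P1) and (P3), $\mathcal{F}$ lies in $\pD^{\geq-1}$ in case
(i) and in $\pD^{\leq b}$ in case (ii). By (P2), $H^k(Y,\mathcal{F})$ vanishes
for $k<c-1$ in the first case and for $k>2g-c+b$ in the second. $\square$

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Cohomology of affine Jacobi varieties}

\subsection{Hecke modifications}

Let $\Bun^j$ be the component of $\Bun$ on which $\chi(E)=j$. Fix a point
$v\in\PP^1$ over which $\pi$ is unramified, with fibre $P_1,\dots,P_N$. Let
$\mathrm{Hk}$ be the stack of inclusions $E'\subset E$ with $\chi(E')=j$ and
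$E/E'$ of length one at $v$. The two projections
$$
  \Bun^{j+1}\stackrel{h}{\longleftarrow}\mathrm{Hk}
  \stackrel{h'}{\longrightarrow}\Bun^{j}
$$
are $\PP^{N-1}$-bundles. We put $\mathsf{H}=Rh'_*h^*$.

We call a perverse sheaf on $\Bun^j$ constant if it is a direct sum of copies of
$\Ql$. Since the groups $\Aut E$ are connected, the simple perverse sheaves are
the intersection complexes of the closures $\overline{\Sigma}_e$, and every
lisse sheaf is constant. So the constant perverse sheaves are closed under
subquotients and extensions.

\begin{lemma}\label{lem:hecke}
  Let $\cG\in\pD^{\geq0}(\Bun^{j+1})$. If $\pH^i(\cG)$ is constant for $i<k$,
  then $\pH^i(\mathsf{H}\cG)$ is constant for $i\leq k$.
\end{lemma}
The proof is given in Appendix B.

\subsection{Constancy of the direct image}

Apply Proposition \ref{prop:Y} with $D=v$, and let $c=\lfloor\eps\gamma-C\rfloor$
be the resulting bound for the codimension. We may assume that $4\leq c\leq g$.
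We identify $Y$ with one of its orbits in $\Pic_v^{g-1}$, and write
$y\mapsto(L_y,\tau_y)$ for the corresponding family. With the help of a local
parameter at $P_1$, the bundles $L_y(jP_1)$ form an orbit in $\Pic_v^{g-1+j}$.
Let $Y^\circ\subset Y$ be an open set, with complement of codimension at least
$c$, on which the maps of these orbits to $\Bun_v$ are smooth for all
$0\leq j\leq c$. Put
$$
  a_j:Y^\circ\to\Bun^j,\quad y\mapsto\pi_*L_y(jP_1),
  \qquad\qquad \cK_j=Ra_{j*}\Ql .
$$
By (P1) we have $\cK_j\in\pD^{\geq0}$.

\begin{proposition}\label{prop:constant}
  The perverse sheaf $\pH^k(\cK_j)$ is constant for $j\geq0$ and $j+k\leq c-3$.
\end{proposition}
{\em Proof.}
Fix $j\leq c-3$. The fibre of $\pi_*L_y((j+1)P_1)$ at $v$ is identified with
$\FF^N$. Let $S\simeq\PP^{N-1}$ be the space of hyperplanes in $\FF^N$. Define
$\Phi:Y\times S\to\Bun^j$ by letting $\Phi(y,s)$ be the sheaf of sections whose
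value at $v$ lies in $s$. Each $\Phi(\,\cdot\,,s)$ is smooth on $Y^\circ$. For a
smooth locally closed subvariety $A\subset S$, let $\cK(A)$ be the direct image
of $\Ql$ under $\Phi:Y^\circ\times A\to\Bun^j$. If $s_1$ is the hyperplane on
which the first coordinate vanishes, then
\begin{equation}\label{two-ends}
  \cK(s_1)=\cK_j,\qquad \cK(S)=\mathsf{H}\cK_{j+1}.
\end{equation}
The second equality is smooth base change, since
$Y^\circ\times S=Y^\circ\times_{\Bun^{j+1}}\mathrm{Hk}$.

Let $A\subset S$ be isomorphic to an affine space, and let $s\in A$. We claim
that
\begin{equation}\label{claim}
  \pH^k(\cK(A))\to\pH^k(\cK(s))\quad\text{is an isomorphism for }k\leq c-3 .
\end{equation}
A complex $\cG$ lies in $\pD^{\geq r}$ if and only if
$H^k(\Sigma_e,j_e^!\cG)=0$ for all $e$ and all $k<r+u(e)$. Put
$\cG_e=Rj_{e*}\Ql[-u(e)]$, which lies in $\pD^{\geq0}$. Since $\Phi$ is smooth on
$Y^\circ\times A$, base change and purity give
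$$
  R\Gamma(\Sigma_e,j_e^!\cK(A))=R\Gamma(Y^\circ\times A,\Phi^*\cG_e)[-u(e)],
$$
and the same holds with $s$ in place of $A$. So it is enough to show that
$$
  H^k(Y^\circ\times A,\Phi^*\cG_e)\to H^k(Y^\circ\times\{s\},\Phi^*\cG_e)
$$
is bijective for $k\leq c-2$. By (P1) and (P2) we may replace $Y^\circ$ by $Y$ in
this range. By Lemma \ref{lem:lisse} (i), the sheaves $R^k\pr_*\Phi^*\cG_e$ with
$k\leq c-2$ are lisse on $S$, hence constant. Constant sheaves on $A$ have no
higher cohomology, so the Leray spectral sequence gives \eqref{claim}.

Any point of $S$ lies on an affine line through $s_1$. Thus \eqref{claim} shows
that $\pH^k(\cK(A))\simeq\pH^k(\cK_j)$ for all such $A$ and all $k\leq c-3$.
Choose linear subspaces $S=S_{N-1}\supset S_{N-2}\supset\cdots\supset S_0$. We
have the Gysin triangles
\begin{equation}\label{gysin}
  \cK(S_{i-1})[-2]\longrightarrow\cK(S_i)\longrightarrow\cK(S_i-S_{i-1})
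  \stackrel{+1}{\longrightarrow}.
\end{equation}

We now argue by induction on $k$, for all $j$ at once. For $k<0$ there is
nothing to prove. Let $k\geq0$ and $j+k\leq c-3$. By the induction hypothesis,
$\cK_j$ and $\cK_{j+1}$ have constant perverse cohomology in degrees less than
$k$. By \eqref{gysin} the same is true of $\cK(S_{N-2})$. The triangle with
$i=N-1$ and \eqref{two-ends} give an exact sequence
$$
  \pH^k(\mathsf{H}\cK_{j+1})\longrightarrow\pH^k(\cK_j)
  \longrightarrow\pH^{k-1}(\cK(S_{N-2})).
$$
The first term is constant by Lemma \ref{lem:hecke}, and the last one is
constant as we have just seen. Hence so is the middle one. $\square$

\subsection{Proof of Theorem \ref{th:cohomology}}\label{sec:koszul}

Let $\jmath:\Bun^\circ\to\Bun^0$ be the open substack of bundles isomorphic to
$\cO(-1)^N$. Let $c_i\in H^{2i}(\Bun^0)$ be the Chern classes of the universal
bundle at a point of $\PP^1$. Let $\vartheta_i\in H^{2i}(\Bun^0)$ be the
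components of the Chern character of the complex $R\Gamma(\PP^1,E)$. The ring
$H^*(\Bun^0)$ is freely generated by the K\"unneth components of the universal
Chern classes \cite{AB,HS}. By the Grothendieck-Riemann-Roch theorem we may
write this as
$$
  H^*(\Bun^0)=\Ql[c_1,\dots,c_N,\vartheta_1,\dots,\vartheta_{N-1}].
$$
We also have $H^*(\Bun^\circ)=\Ql[c_1,\dots,c_N]$, and $\jmath^*\vartheta_i=0$
because $R\Gamma(\PP^1,E)=0$ on $\Bun^\circ$.

Let $\cC_i$ be the cone of $\vartheta_i:\Ql[-2i]\to\Ql$, and put
$\cC=\cC_1\otimes\cdots\otimes\cC_{N-1}$. It is a successive extension of sheaves
$\Ql[-r]$ with $r\geq0$. Choose retractions $\jmath^*\cC_i\to\Ql$. For every
complex $\cG$ on $\Bun^0$ they define a natural map
$$
  \kappa_{\cG}:R\Gamma(\Bun^0,\cC\otimes\cG)\longrightarrow
  R\Gamma(\Bun^\circ,\jmath^*\cG).
$$
The $\vartheta_i$ form a regular sequence which generates the kernel of
$\jmath^*$, so $\kappa_{\Ql}$ is an isomorphism. By
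Proposition \ref{prop:constant}, $\kappa_\cG$ is then an isomorphism for
$\cG={}^p\tau_{\leq c-3}\cK_0$. For $\cG={}^p\tau_{\geq c-2}\cK_0$ both sides of
$\kappa_\cG$ lie in degrees at least $c-2$. Hence $\kappa_{\cK_0}$ is bijective
in degrees $k\leq c-4$.

Let $a:\Pic^{g-1}(X)\to\Bun^0$ be given by the Poincar\'e bundle which is trivial
along $P_1$, and let $\nu:Y\to\Pic^{g-1}(X)$ be the natural map. Then
$a_0=a\circ\nu$ on $Y^\circ$. By the projection formula and (P2), we have shown
that the lower arrow of
$$
  \begin{array}{ccc}
    H^k(\Pic^{g-1}(X),a^*\cC) & \longrightarrow & H^k(\Jaff)\\[1mm]
    \big\downarrow & & \big\downarrow\\[1mm]
    H^k(Y,\nu^*a^*\cC) & \longrightarrow & H^k(\nu^{-1}\Jaff)
  \end{array}
$$
is bijective for $k\leq c-4$. Since $\nu$ is an isogeny, the left arrow is
bijective and the right arrow is injective. So the upper arrow is bijective too.

The Chern character of the direct image of the Poincar\'e bundle is $-\theta$
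\cite[Ch.~VIII, \S2]{ACGH}. Thus $a^*\vartheta_1=-\theta$, and
$a^*\vartheta_i=0$ for $i\geq2$. For $i\geq2$ it follows that
$a^*\cC_i\simeq\Ql\oplus\Ql[1-2i]$. On $\Jaff$ the retraction then has the form
$(1,\xi_i)$ with $\xi_i\in H^{2i-1}(\Jaff)$. Multiplication by $\theta$ is
injective on $H^{k-1}(J(X))$ for $k\leq g$. In these degrees the cohomology of
$a^*\cC_1$ is therefore $H^*(J(X))/(\theta)$. So the upper arrow is the map in
Theorem \ref{th:cohomology}, which is proved over $\overline{\FF}_p$.

Finally let $\pi$ be defined over $\mathbb{C}$. Spread out $\pi$ and its Galois
closure over a finitely generated ring. Over a dense open subset of the base,
the Galois closure has smooth connected geometric fibres, so that $\gamma$ is
constant. After shrinking further, the cohomology rings of $J(X)$ and $\Jaff$,
the map between them and the class $\theta$ are the same for all geometric
fibres \cite[Th.\ finitude]{SGA}. It remains to choose a closed point whose
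residue characteristic does not divide $2N\ell$. $\square$

\subsection{Spectral curves}\label{sec:spectral}

For a smooth spectral curve we have $\cA=\bigoplus_{i=0}^{N-1}\cO(-im)$. If
$\pi':X'\to\PP^1$ is an intermediate cover of degree $N'>1$, then
$\pi'_*\cO_{X'}/\cO$ is a subsheaf of $\cA/\cO$. So all its summands have degree
at most $-m$, and $g(X')\geq(N'-1)(m-1)$. Therefore
\begin{equation}\label{gamma-m}
  \gamma\geq m-1,\qquad g\leq N^2m ,
\end{equation}
whether $\pi$ is primitive or not. By Theorem \ref{th:cohomology}, the Poincar\'e
polynomial of $\MF$ agrees with
$$
  (1+t)^{2g}(1-t^2)\prod_{i=2}^{N-1}(1+t^{2i-1})
$$
up to degree $\eps m-C$. For $N=2$ the Betti numbers are
$\binom{2g}{k}-\binom{2g}{k-2}$, in agreement with \cite{Nakayashiki}. For $N=3$
they are $\binom{2g}{k}-\binom{2g}{k-2}+\binom{2g}{k-3}-\binom{2g}{k-5}$. When $m$
is large, the number of sheets can be read off from the cohomology of $\MF$.

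%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Equidistribution over finite fields}

\subsection{One Hecke step}

Now $\pi$ and $D$ are defined over $\FF_q$. The number $h=|\Pic^d_D(\FF_q)|$ does
not depend on $d$, and the Weil bound gives
\begin{equation}\label{h}
  h\geq|J(X)(\FF_q)|\geq(\sqrt q-1)^{2g}\geq C^{-g}q^g .
\end{equation}
For a bundle with level structure $\bE=(E,\alpha)$ of any degree, let $\cN(\bE)$
be the number of isomorphism classes of triples $(L,\tau,\iota)$ over $\FF_q$,
where $\iota:a(L,\tau)\to\bE$ is an isomorphism. Thus
\begin{equation}\label{N}
  \cN(\bE)=h\,|\Aut\bE|\,\mu_X(\bE).
\end{equation}

We need an auxiliary place. Let $\delta$ be the least integer with
$q^{\delta/2}\geq C(g+n+1)$. The curve $X$ has at least $q^\delta-2gq^{\delta/2}$
points over $\FF_{q^\delta}$. At most $C(q^{\delta/2}+g+n)$ of them map to $D$,
to a branch point, or to a point defined over a smaller field. So for suitable
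$C$ there is a closed point $\mathfrak{p}\in X$ of degree $\delta$ whose image $v$
has degree $\delta$, lies outside $D$, and is not a branch point. Note that
\begin{equation}\label{delta}
  q^\delta\leq Cq\,(g+n+1)^2 .
\end{equation}

We call $\bE'=(E',\alpha)$ an elementary modification of $\bE=(E,\alpha)$ if
$E'\subset E$ and $E/E'$ is isomorphic to the residue field $\FF_q(v)$. Put
$$
  R(\sigma)=C^{\,g}\,q^{-\eps\gamma+C(\sigma+n+\delta+1)} .
$$

\begin{proposition}\label{prop:step}
  If $\bE'$ is an elementary modification of $\bE$, then
  $|\cN(\bE)-\cN(\bE')|\leq h\,R(\sigma(E))$.
\end{proposition}
{\em Proof.}
Put $\sigma=\sigma(E)$ and $D^+=D+v$. Let $V\subset E|_v$ be an
$\FF_q(v)$-subspace of dimension $1$ or $N-1$. Let $S$ be the variety of
subspaces of $\cA|_v$ of the same dimension, regarded over $\FF_q$ by Weil
restriction. Over $\overline{\FF}_q$ it is $(\PP^{N-1})^\delta$.

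Let $Z$ be the variety of quadruples $(L,\tau,\tau_v,\iota)$. Here
$(L,\tau,\iota)$ is a triple as in the definition of $\cN(\bE)$, and $\tau_v$ is
a trivialization of $L$ along $\pi^*v$, viewed as an isomorphism
$\cA|_v\to(\pi_*L)|_v$. Define
$$
  r:Z\to S,\qquad r(L,\tau,\tau_v,\iota)=(\iota\tau_v)^{-1}(V).
$$

{\em Step 1.} We show that $R^kr_!\Ql$ is geometrically constant for
\begin{equation}\label{k0}
  k>k_0:=2g-\eps\gamma+C(\sigma+n+\delta+1).
\end{equation}
We work over $\overline{\FF}_q$. Let $\mathfrak{M}$ be the stack of bundles with a
level structure along $D$ and a subspace of the fibre at $v$, and let
$i:\mathrm{pt}\to\mathfrak{M}$ be the point $(E,\alpha,V)$. Then $Z$ is the base
change of $i$ by the morphism
$$
  \Pic^d_{D^+}\times S\to\mathfrak{M},\qquad
  (L,\tau,\tau_v,s)\mapsto(\pi_*L,\tau,\tau_v(s)).
$$
Take $Y$ and $T$ as in Proposition \ref{prop:Y} for the divisor $D^+$. Identify
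$Y$ with an orbit in $\Pic^d_{D^+}$, and compose the above morphism with the
finite surjection $Y\times T\to\Pic^d_{D^+}$. We obtain
$\Phi:Y\times T\times S\to\mathfrak{M}$. By proper base change and the trace map,
$Rr_!\Ql$ is a direct summand of the direct image with compact support of
$\Phi^*Ri_!\Ql$ to $S$.

For fixed $(t,s)$, the map $\Phi(\,\cdot\,,t,s)$ is the restriction of $a$ to a
$Y$-orbit, followed by a smooth map $\Bun_{D^+}\to\mathfrak{M}$. So it is smooth
outside a subset of $Y$ which is independent of $(t,s)$ and has codimension at
least $c=\eps\gamma-C(n+\delta+1)$. The fibres of $i$ have dimension at most
$\dim\Aut E$, so $Ri_!\Ql\in D^{\leq b}$ with $b=2N^2(\sigma+1)$. By
Lemma \ref{lem:lisse} (ii), the sheaves $R^k\pr_*\Phi^*Ri_!\Ql$ on $T\times S$ are
lisse for $k\geq2g-c+b+2$. Since $S$ is proper and simply connected, these
sheaves are pulled back from $T$. Their direct images with compact support to
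$S$ are therefore constant. The remaining sheaves contribute only to degrees at
most $2g-c+b+1+2\dim T$. This proves the assertion.

{\em Step 2.} We bound the Betti numbers of a fibre $r^{-1}(s)$. Transport
$(L,\tau,\tau_v)$ to $E$ by $\iota$. A point of $Z$ then becomes an algebra
homomorphism $\phi:\cA\to\End E$ together with a generator $\tau^+$ of
$E|_{D^+}$ as an $\cA$-module. (Any such $\phi$ makes $E$ a line bundle on the
smooth curve $X$.) Put $\beta(x)=\phi(x)\tau^+$. The fibre is defined by the
equations
$$
  \phi(1)=1,\quad\phi(xy)=\phi(x)\phi(y),\quad
  \beta'\beta=1,\quad\beta|_D=\lambda\alpha,\quad\beta(s)\subset V
$$
in the unknowns $\phi$, $\tau^+$, $\beta'\in\Hom(E|_{D^+},\cA|_{D^+})$ and
$\lambda\in\cO_D$. Since $\deg\cA=-(g+N-1)$ and no summand of $\cA$ has positive
degree, the spaces $\Hom(\cA,\End E)$ and $\Hom(\cA\otimes\cA,\End E)$ have
dimension at most $C(g+\sigma+1)$. So the number of unknowns and the number of
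equations are at most $C(g+\sigma+n+\delta)$, and the equations have degree at
most $3$.

For a variety defined by $n_2$ equations of degree at most $d_0$ in $n_1$
variables, the sum of the Betti numbers with compact support is at most
$3(d_0+2)^{n_1+n_2}$ \cite[Theorem 12]{Katz}. For $r^{-1}(s)$ the sum is thus at
most $C^{g+\sigma+n+\delta}$.

{\em Step 3.} Apply the trace formula to two fibres $r^{-1}(s)$ and $r^{-1}(s')$
with $s,s'\in S(\FF_q)$. By Step 1 the terms of degree $k>k_0$ are equal. In
degrees $k\leq k_0$ the eigenvalues of Frobenius have absolute value at most
$q^{k_0/2}$ \cite{Deligne}. By Step 2, \eqref{k0} and \eqref{h},
\begin{equation}\label{fibres}
  \bigl|\,|r^{-1}(s)(\FF_q)|-|r^{-1}(s')(\FF_q)|\,\bigr|\leq h\,R(\sigma).
\end{equation}

Take for $V$ the hyperplane $E'/E(-v)$, and let $s_0\subset\cA|_v$ be the
hyperplane of functions which vanish at $\mathfrak{p}$. The subspace
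$\tau_v(s_0)$ does not depend on $\tau_v$. Let $\cN_0$ be the number of triples
$(L,\tau,\iota)$ for $\bE$ such that $\iota(\pi_*L(-\mathfrak{p}))=E'$, and let
$h_v$ be the number of units of $\cA|_v$. Then
$$
  |Z(\FF_q)|=h_v\,\cN(\bE),\qquad |r^{-1}(s_0)(\FF_q)|=h_v\,\cN_0 .
$$
We sum \eqref{fibres} over $s$ with $s'=s_0$. As $|S(\FF_q)|\leq q^{N\delta}$, we
get, after a change of $C$,
$$
  \bigl|\,\cN(\bE)-|\PP^{N-1}(\FF_{q^\delta})|\,\cN_0\,\bigr|\leq h\,R(\sigma).
$$

Now repeat the argument for $\bE'$, whose width is at most $\sigma+\delta$. Take
for $V$ the line $E(-v)/E'(-v)\subset E'|_v$, and for $s_0$ the line of functions
supported at $\mathfrak{p}$. The role of $\cN_0$ is played by the number of
triples $(L',\tau,\iota')$ for $\bE'$ with $\iota'(\pi_*L'(\mathfrak{p}))=E$. The
substitution $L'=L(-\mathfrak{p})$ shows that this number is $\cN_0$ again. So
$\cN(\bE')$ satisfies the same estimate, and the proposition follows. $\square$

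\subsection{Proof of Theorem \ref{th:duke}}

Twisting by $\cO(1)$, we may assume that the bundles in $\cX$ have degree between
$0$ and $N-1$. We may also assume that $\gamma>Nn$, since otherwise the estimate
is trivial. Fix a trivialization of $\cO(1)$ along $D$. The determinant of the
level structure then defines a map
$$
  \det:\cX\to\cO_D^\times\big/\FF_q^\times(\cO_D^\times)^N ,
$$
whose fibres we call determinant classes.

\begin{lemma}\label{lem:chain}
  Two elements of width at most $\sigma$ in the same determinant class can be
  joined by a chain of elementary modifications and their inverses. The length
  of the chain, and the widths of its members, are at most
  $C(\sigma+n+\delta+1)$.
\end{lemma}
The proof is given in Appendix C.

The measures $\mu$ and $\mu_X$ give the same mass to each determinant class.
Indeed, $\PGL_N(\cO_D)$ preserves $\mu$ and permutes the classes transitively.
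On the other hand, $\det a(L,\tau)$ is, up to a fixed factor, the image of the
norm of $(L,\tau)$ in the ray class group of $\FF_q(z)$ modulo $D$. By class
field theory, the cokernel of the norm is the Galois group of the largest
abelian subextension of $\FF_q(X)$ whose conductor divides $D$. This
subextension has genus at most $Nn<\gamma$, so it is trivial. Hence the norm is
surjective, and $\mu_X$ is uniform on the set of classes.

Next we estimate the set $\cX_{>\sigma}$ of elements of width greater than
$\sigma$. We have $|\Aut E|\geq2^{-N}q^{N^2+u(e)}$ and $u(e)\geq\sigma(E)-1$, and
there are at most $(\sigma'+1)^N$ types $e$ of width $\sigma'$. The balanced
bundle has at most $q^{N^2}$ automorphisms. It follows that
\begin{equation}\label{tail1}
  \mu(\cX_{>\sigma})\leq q^{C-\sigma/2},\qquad
  M:=\sum_{\bE\in\cX}\frac{1}{|\Aut\bE|}\leq q^{C(n+1)} .
\end{equation}
If $\pi_*L$ has width greater than $\sigma$, then $e_1\geq l$ or $e_N\leq-l$,
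where $l=\lceil\sigma/2\rceil$. So one of the line bundles
$$
  L\otimes\pi^*\cO(-l),\qquad\omega_X\otimes L^{-1}\otimes\pi^*\cO(2-l)
$$
has a nonzero section. Both have degree at most $g+2N-\sigma$. By the Riemann
hypothesis for $X$, there are at most $2\cdot4^gq^{b}$ effective divisors of
degree $b$. Together with \eqref{h} this gives
\begin{equation}\label{tail2}
  \mu_X(\cX_{>\sigma})\leq C^{\,g}q^{C-\sigma}.
\end{equation}

By \eqref{N} we have $\mu_X(\bE)/\mu(\bE)=M\,\cN(\bE)/h$. Consider the elements
of width at most $\sigma$ in one determinant class. By
Proposition \ref{prop:step}, Lemma \ref{lem:chain} and \eqref{tail1}, this ratio
varies among them by at most $R(\sigma)$, after a change of $C$. Since the two
measures agree on each class, we conclude that
$$
  \sum_{\bE\in\cX}|\mu_X(\bE)-\mu(\bE)|
  \leq R(\sigma)+2\mu(\cX_{>\sigma})+2\mu_X(\cX_{>\sigma}).
$$
Choose $\sigma=\lfloor\eps\gamma/2C\rfloor$, with the constants which occur in
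$R(\sigma)$. By \eqref{delta} we have $q^{C\delta}\leq C_1^{\,g}q^{C_1(n+1)}$,
where $C_1$ depends only on $N$. The theorem now follows from \eqref{tail1} and
\eqref{tail2}. $\square$

\subsection{Polynomial matrices}

We prove Corollary \ref{cor:matrices}. A matrix with characteristic polynomial
$F$ is the same as a line bundle $L$ on $X$ together with an isomorphism
$\pi_*L\simeq\cO^N$, taken up to scalars \cite{Beauville}. So the number of
matrices is $|\PGL_N(\FF_q)|\cdot|J(X)(\FF_q)|$ times the $\mu_X$-measure of the
locus where $E\simeq\cO^N$. Siegel's formula \cite{HN} reads
$$
  \sum_{\deg E=0}\frac{1}{|\Aut E|}
  =\frac{q^{1-N^2}}{q-1}\prod_{i=2}^{N}\frac{1}{(1-q^{-i})(1-q^{1-i})}.
$$
Hence the $\mu$-measure of the same locus is $\prod_{i=1}^{N-1}(1-q^{-i})$, which
exceeds $1/4$. By \eqref{gamma-m}, the bound in Theorem \ref{th:duke} is at most
$q^{C-\eps m}$ once $q$ is large and $n$ is at most a small multiple of $m$.
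Taking for $D$ a rational point, we obtain the first assertion.

For the second, let $D$ be the divisor of $b(z)$, and use the basis
$1,w,\dots,w^{N-1}$ of $\cO_{\pi^*D}$. A matrix together with a trivialization
$\tau$ gives an element $\alpha\in\PGL_N(\cO_D)$. The matrix is congruent modulo
$b$ to the conjugate of the companion matrix by $\alpha$. Theorem \ref{th:duke},
restricted to the locus $E\simeq\cO^N$, says that $\alpha$ is uniformly
distributed up to the stated error. $\square$

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection*{Appendix A ~ Proof of Lemma \ref{lem:slope}}

The first half of the proof is modelled on that of the Grauert-M\"ulich theorem
\cite{OSS}. A general line bundle of degree $g-1$ has no cohomology, so $E$ is a
twist of $\cO^N$ and $\End E$ is trivial. Write $\cV=\cV(L)=\bigoplus_i\cO(b_i)$
with $0\leq b_1\leq b_2\leq\cdots$. Let $\cV^+$ be the sum of the summands which
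come after the first jump $b_{i+1}-b_i\geq2$, and put $\cV^+=0$ if there is no
such jump. Then $\cV^-=\cV/\cV^+$ is nonzero, and
$$
  \beta:=\deg\cV^-\leq N^2(b_1+N^2).
$$

The algebra $\cA$ acts on $\cV$ by commutators. The first order deformation of
$L$ given by $u\in H^1(\cA)$ deforms $\cV$ by the class
$\mathrm{ad}(u)\in H^1(\End\cV)$. Near a general $L$ the splitting type of $\cV$
is constant, so the family is locally trivial and $\mathrm{ad}(u)=0$ for all $u$.
Therefore the sheaf map
$$
  \cA\to\mathcal{H}:=\mathcal{H}om(\cV^+,\cV^-)
$$
induced by $\mathrm{ad}$ is zero on $H^1$. By Serre duality its transpose is zero
on $H^0(\mathcal{H}^\vee\otimes\omega)$. But $\mathcal{H}^\vee\otimes\omega$ is
globally generated, by the choice of $\cV^+$. So the sheaf map is zero, and
$\cV^+$ is stable under $\mathrm{ad}(\cA)$.

Put $K=\FF(X)$ and $\mathfrak{g}=\End_{\FF(z)}(K)$. Let
$\mathcal{M}\subset\End E$ be the inverse image of $\cV^+$, and let
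$\mathfrak{m}\subsetneq\mathfrak{g}$ be its generic fibre. Over an algebraic
closure of $\FF(z)$, the field $K$ becomes the algebra of diagonal matrices. The
linear forms $x_i-x_j$ $(i\neq j)$ are pairwise distinct, because $p\neq2$. So
$\mathfrak{m}$ is spanned by the diagonal matrices and some of the matrix units.
In particular $K\mathfrak{m}\subset\mathfrak{m}$. Consider the algebra
$$
  \mathfrak{b}=\{x\in\mathfrak{g}~|~x\mathfrak{m}\subset\mathfrak{m}\},\qquad
  K\subset\mathfrak{b}\subset\mathfrak{m}.
$$
Its centralizer $K'$ is a subfield of $K$. As $K$ is a simple
$\mathfrak{b}$-module, the density theorem gives $\mathfrak{b}=\End_{K'}(K)$.
Hence $K'\neq\FF(z)$.

It remains to compare degrees. The subbundle $\mathcal{B}\subset\End E$ with
generic fibre $\mathfrak{b}$ is the kernel of
$\End E\to\mathcal{H}om(\mathcal{M},\cV^-)$. Both $\mathcal{M}^\vee$ and $\cV^-$
are globally generated of degree $\beta$, so all summands of the target have
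degree at most $2\beta$. Thus $-\deg\mathcal{B}\leq2N^2\beta$. In the same way
the subbundle $\cA'\subset\End E$ with generic fibre $K'$ is the kernel of the
commutator map $\End E\to\mathcal{H}om(\mathcal{B},\End E)$. This gives
$-\deg\cA'\leq-N^2\deg\mathcal{B}$. Now $\cA'=K'\cap\cA$ is the direct image of
the structure sheaf of the curve $X'$ with function field $K'$. Therefore
$$
  \gamma\leq g(X')\leq-\deg\cA'\leq2N^4\beta\leq2N^6(b_1+N^2).\qquad\square
$$

\subsection*{Appendix B ~ Proof of Lemma \ref{lem:hecke}}

The functor $\mathsf{H}$ preserves $\pD^{\geq0}$ by (P1), and
$\mathsf{H}\Ql=\Ql\otimes H^*(\PP^{N-1})$. By truncation it is enough to show
that $\cG'=\pH^0(\mathsf{H}\cG)$ is constant for every perverse sheaf $\cG$.

Since $h'$ is smooth with connected fibres, the adjunction map
$h'^*\cG'\to h^*\cG$ is injective. Moreover $h^*$ and $h'^*$ take simple
perverse sheaves to simple ones \cite[4.2.6]{BBD}. Let the intersection complex
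of $\overline{\Sigma}_e$ be a constituent of $\cG'$. Its pull-back by $h'$ is
then the pull-back by $h$ of a constituent of $\cG$. Comparing supports, we see
that $h'^{-1}(\overline{\Sigma}_e)$ is a union of fibres of $h$. In other words,
if $E_1$ and $E_2$ both have colength one at $v$ in the same bundle, and if
$E_1\in\overline{\Sigma}_e$, then $E_2\in\overline{\Sigma}_e$.

Let $E_1$ be of type $e$, and suppose that $e_1-e_N\geq2$. We obtain such an
$E_2$ by raising $e_N$ by one and then lowering $e_1$ by one. It satisfies
$h^0(E_2(-e_1))<h^0(E_1(-e_1))$, so it does not lie in $\overline{\Sigma}_e$.
This is a contradiction. Hence $\Sigma_e$ is the open stratum, and all
constituents of $\cG'$ are $\Ql$. $\square$

\subsection*{Appendix C ~ Proof of Lemma \ref{lem:chain}}

Let $\bE_1$ and $\bE_2$ be the two elements. We look for an isomorphism between
them over $\PP^1-v$ with a pole of order at most $l$ at $v$, where
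$l\delta\leq C(\sigma+n+\delta+1)$. We call such an isomorphism small. Between
bundles of the same degree its determinant has neither zeros nor poles, so it
preserves the determinant class. Its inverse is small by Cramer's rule, and so
is a composition of boundedly many small isomorphisms.

A small isomorphism gives the required chain. Indeed, $E_1(-lv)$ is contained in
both $E_1$ and $E_2$, and we take composition series of the two quotients. Each
has length $Nl$, and all the intermediate bundles have width at most
$2\sigma+l\delta$.

First let $b_1+b_2=b_1'+b_2'$ with $b_1\geq b_2$. Let $x_0,x_1$ be homogeneous
coordinates on $\PP^1$, and let $\varpi$ be the form of degree $\delta$ which
defines $v$. Choose $l\geq0$ such that $i=b_1'-b_1+l\delta$ and
$j=b_2'-b_1+l\delta$ are nonnegative. Since $2l\delta-(i+j)=b_1-b_2\geq0$, we can
write $\varpi^{2l}=x_0^iQ-x_1^jP$ with forms $P$ and $Q$. Then
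$$
  \varpi^{-l}\begin{pmatrix}x_0^i&P\\x_1^j&Q\end{pmatrix}:\
  \cO(b_1)\oplus\cO(b_2)\to\cO(b_1')\oplus\cO(b_2')
$$
is an isomorphism outside $v$. Applying this $N-1$ times, we find small
isomorphisms from $E_1$ and $E_2$ to $E_0=\cO^{N-1}\oplus\cO(\deg E_1)$.

We are reduced to two level structures on $E_0$ in the same determinant class.
After rescaling by a unit of $\cO_D$ and acting by a constant diagonal matrix,
they differ by an automorphism of $E_0|_D$ of determinant one. As $\cO_D$ is a
product of local rings, Gaussian elimination writes this automorphism as a
product of at most $C$ elementary matrices. For $l\delta\geq n+N$ and $|b|<N$,
the restriction $H^0(\cO(b)(lv))\to H^0(\cO(b)|_D)$ is surjective. So each
elementary matrix lifts to a small automorphism of $E_0$. $\square$

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\begin{thebibliography}{99}

\bibitem{Mumford}
D.~Mumford, {\it Tata Lectures on Theta II\/} (Birkh\"auser, 1984).

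\bibitem{Beauville}
A.~Beauville, Acta Math. \textbf{164}, 211 (1990).

\bibitem{SZ}
F.~A. Smirnov and V.~Zeitlin, math-ph/0111038 and math-ph/0203037.

\bibitem{Inoue}
R.~Inoue, {\it The matrix realization of affine Jacobi varieties and the
extended Lotka-Volterra lattice\/}, arXiv preprint (2003).

\bibitem{NS1}
A.~Nakayashiki and F.~A. Smirnov, Comm. Math. Phys. \textbf{217}, 623 (2001).

\bibitem{Nakayashiki}
A.~Nakayashiki, Contemp. Math. \textbf{309}, 177 (2002).

\bibitem{IY}
R.~Inoue and T.~Yamazaki, math-ph/0501048.

\bibitem{NS2}
A.~Nakayashiki and F.~A. Smirnov, math/0012251.

\bibitem{MS}
D.~Martin and F.~Smirnov, arXiv:1506.08042.

\bibitem{Debarre}
O.~Debarre, Bull. Soc. Math. France \textbf{128}, 283 (2000).

\bibitem{Larson}
H.~K. Larson, Invent. Math. \textbf{224}, 767 (2021).

\bibitem{Duke}
W.~Duke, Invent. Math. \textbf{92}, 73 (1988).

\bibitem{ELMV}
M.~Einsiedler, E.~Lindenstrauss, Ph.~Michel, and A.~Venkatesh, Ann. of Math.
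\textbf{173}, 815 (2011).

\bibitem{OpenAI}
OpenAI, {\it Equidistribution of prime-degree torus packets with arbitrary
local type\/}, preprint (2026), \texttt{github.com/openai/math}.

\bibitem{ST}
V.~Shende and J.~Tsimerman, Duke Math. J. \textbf{166}, 3461 (2017).

\bibitem{Sawin}
W.~Sawin, Duke Math. J. \textbf{170}, 997 (2021).

\bibitem{BBD}
A.~Beilinson, J.~Bernstein, and P.~Deligne, Ast\'erisque \textbf{100} (1982).

\bibitem{Illusie}
L.~Illusie, Ast\'erisque \textbf{223}, 9 (1994).

\bibitem{Serre}
J.-P. Serre, {\it Algebraic Groups and Class Fields\/} (Springer-Verlag, 1988).

\bibitem{SGA}
P.~Deligne, {\it Cohomologie \'etale (SGA $4\frac12$)\/}, Lecture Notes in
Mathematics \textbf{569} (1977).

\bibitem{AB}
M.~F. Atiyah and R.~Bott, Philos. Trans. Roy. Soc. London A \textbf{308}, 523
(1983).

\bibitem{HS}
J.~Heinloth and A.~H.~W. Schmitt, Doc. Math. \textbf{15}, 423 (2010).

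\bibitem{ACGH}
E.~Arbarello, M.~Cornalba, P.~A. Griffiths, and J.~Harris, {\it Geometry of
Algebraic Curves I\/} (Springer-Verlag, 1985).

\bibitem{Katz}
N.~M. Katz, Finite Fields Appl. \textbf{7}, 29 (2001).

\bibitem{Deligne}
P.~Deligne, Publ. Math. IH\'ES \textbf{52}, 137 (1980).

\bibitem{HN}
G.~Harder and M.~S. Narasimhan, Math. Ann. \textbf{212}, 215 (1975).

\bibitem{OSS}
C.~Okonek, M.~Schneider, and H.~Spindler, {\it Vector Bundles on Complex
Projective Spaces\/} (Birkh\"auser, 1980).

\end{thebibliography}
\end{document}
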